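\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}
\def\bA{\mathbb A}\def\bD{\mathbb D}\def\bE{\mathbb E}
\def\bL{\mathbb L}\def\bT{\mathbb T}\def\Gm{\mathbb G_m}
\def\A{\mathcal A}\def\B{\mathcal B}\def\F{\mathcal F}\def\K{\mathcal K}
\def\cL{\mathcal L}\def\M{\mathcal M}\def\cO{\mathcal O}\def\X{\mathcal X}
\def\h{\mathfrak h}\def\fu{\mathfrak u}\def\sH{\mathsf H}
\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}\def\la{\lambda}\def\La{\Lambda}
\def\pd{\partial}
\def\cEnd{\mathcal E{\rm nd}}\def\cHom{\mathcal H{\rm om}}
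\def\Hdg{{\rm Hdg}}\def\sst{{\rm sst}}\def\Betti{{\rm Betti}}
\def\ch{{\rm ch}}\def\DR{{\rm DR}}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\SSym}{SSym}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator*{\colim}{colim}

\title{The Hodge homology of moduli stacks of complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\M$ be the derived moduli stack of objects in a smooth and proper complex dg-category. We prove that descendents freely generate the Hodge cohomology of $\M$ over $H^*(\M,\cO)$, and that Joyce's construction makes the Hodge homology of $\M$ a lattice vertex algebra on Hochschild homology. For every smooth projective variety, Calabi--Yau 3- and 4-folds included, we express this homology in terms of semi-topological K-theory, construct a conformal element for pairs, and show that all rational Chern classes on $\M$ are polynomials in descendents.
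\end{abstract}

\tableofcontents

\section{Introduction}

Joyce \cite{Jo} puts a vertex algebra structure on the homology of the moduli stack $\M$ of objects in a dg-category $\A$. Wall-crossing formulas for surfaces, Fano 3-folds and Calabi--Yau 4-folds are written in the associated Lie algebra \cite{GJT}. To calculate with them one needs to know the vertex algebra.

Gross \cite{Gr} found it for $\A={\rm Perf}(X)$ when $X$ is \emph{in class D}, meaning that $K_i^{\sst}(X)\to K_i^{\rm top}(X)$ is bijective for $i>0$ and injective for $i=0$. In that case the cohomology of each component of $\M$ is freely generated by \emph{descendents}, the K\"unneth components of the Chern character of the universal complex, and the homology is a lattice vertex algebra. Bojko--Lim--Moreira \cite{BLM} corrected some details and constructed a conformal element in the version for pairs. They assume further that $H^{p,q}(X)=0$ for $|p-q|>1$, and they leave open both the general case and the reason that Hodge degrees appear in their formulas.

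No Calabi--Yau variety of dimension at least three is in class D. Gross's description is false for them, since some descendents of positive degree vanish (Example \ref{ex}). We show that they reappear, and become free generators, in the Hodge cohomology of the \emph{derived} stack,
\[
H^*_{\Hdg}(\M)=\bigoplus_{k\ge0}H^{*-k}(\M,\wedge^k\bL_\M).
\]
Let $H_*^{\Hdg}(\M)$ be the corresponding homology, and let $\La=H_*(\M,\cO)$ be its summand with $k=0$. Each functional $\ga$ on the Hochschild homology $HH_*(\A)$ gives descendents $\ch_j(\ga)$ of form degree $j\ge0$. For a smooth projective variety $X$, let
\[
c_i:K_i^{\sst}(X)\otimes\C\longrightarrow\bigoplus_pH^{2p-i}(X,\C)/F^p\qquad(i\in\Z)
\]
be the Chern character modulo the Hodge filtration, where $K_i^{\sst}=0$ for $i<0$. We write $\SSym$ for the free graded-commutative algebra.

\begin{thm}[see Thms.~\ref{free}, \ref{coh} and \ref{fields}]\label{main}
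Let $\A$ be any saturated dg-category over $\C$.
\begin{itemize}
\item[1.] The algebra $H^*_{\Hdg}(\M)$ is freely generated over $H^*(\M,\cO)$ by the $\ch_j(\ga)$, for $j\ge1$ and $\ga$ in a basis of $HH_*(\A)^*$.
\item[2.] Joyce's formula makes $H_*^{\Hdg}(\M)$ a vertex algebra. It is the lattice vertex algebra (Def.~\ref{latdef})
\[
\La\otimes\SSym\big(HH_*(\A)\otimes t^{-1}\C[t^{-1}]\big)
\]
of the symmetrized Euler pairing, with coefficients in $\La$.
\item[3.] If $\A={\rm Perf}(X)$ for any smooth projective variety $X$, then
\begin{equation}\label{Lambda}
\La\cong\C[K_0^{\sst}(X)]\otimes\SSym\Big(\bigoplus_{i>0}\ker c_i\oplus\bigoplus_{i\in\Z}\coker c_i\Big),
\end{equation}
with $\ker c_i$ in degree $i$ and $\coker c_i$ in degree $i-1$.
\end{itemize}
\end{thm}

The proof of part 3 determines the whole spectral sequence from Hodge homology to Betti homology. We draw two consequences. The first is the generation statement of \cite{Gr} for algebraic classes, in ordinary cohomology and for every $X$. It says that perfect complexes on $\M$ provide no insertions other than descendents.

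\begin{thm}[see Thm.~\ref{alg} and Cor.~\ref{conf}]\label{second}
Let $X$ be any smooth complex projective variety.
\begin{itemize}
\item[1.] The Chern classes in $H^*(\M_\al,\Q)$ of any perfect complex on a component $\M_\al$ of the derived stack $\M$ are polynomials in descendents.
\item[2.] The vertex algebra for pairs, formed in Hodge homology, has a conformal element of central charge $2\chi_{\rm top}(X)$. On each component, conformal weight is form degree plus a constant.
\end{itemize}
\end{thm}

\begin{ex}\label{ex}
If $X$ is in class D and $H^{p,q}(X)=0$ for $|p-q|>1$, every $c_i$ is onto. The spectral sequence degenerates, and we get the associated graded of the homology studied in \cite{Gr,BLM}. For a K3 surface, $\La$ is free over $\C[K_0^{\sst}(X)]$ on one class of degree $2$ and one of degree $-1$.

Suppose that $H^{0,p}(X)\ne0$ with $p\ge3$, and choose $j$ with $i=2j-p\in\{1,2\}$. The component of $\ch_j$ along $H^{0,p}(X)$ has Hodge type $(j,j-p)$ with $j-p<0$, so it is zero in Betti cohomology by Lemma \ref{proj}. Thus $c_i$ is not onto and $X$ is not in class D. In Hodge cohomology this descendent is a free generator. For a Calabi--Yau 3-fold it is the $(-1)$-shifted symplectic form.
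\end{ex}

\begin{rem}
We do not compute $K_*^{\sst}(X)$ itself, so the Betti numbers of $\M$ for Calabi--Yau 3- and 4-folds remain unknown. The theorem confines the unknown groups to the coefficient algebra $\La$. For $i>\dim X$ the map $c_i$ is the comparison with topological K-theory, which Suslin's conjecture predicts to be bijective \cite{FHW}. By (\ref{Lambda}) this would mean that $\La$ has no generators in degrees above $\dim X$.
\end{rem}

For bundles on a curve, Hodge cohomology was computed by Teleman--Woodward \cite{TW}. The forms $\ch_j(\ga)$ appear in Brav--Dyckerhoff \cite{BD}. Part 1 of Theorem \ref{main} is a global relative of the stable representation homology of Berest--Ramadoss \cite{BR} and of the Dundas--McCarthy theorem \cite{DM}. The same Fock space is the Hochschild homology of the symmetric powers of $\A$ \cite{ABL,No}. The closest result to part 3 is due to Pridham \cite{Pr}, who showed that real smooth functions on the K-theory presheaf are dual to the fibre of the Chern character from $K^{\sst}$ to cyclic homology.

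Section 2 sets up Hodge homology and Chern characters, and section 3 defines lattice vertex algebras with coefficients. In section 4 we prove a first fundamental theorem of invariant theory for $\M$ and deduce the homology from it. Section 5 identifies the fields.

\section{Derived geometry background}

All constructions are derived and over $\C$. Signs follow the Koszul rule, and powers of $2\pi\sqrt{-1}$ are suppressed. We write $(-)^*$ for the $\C$-linear dual and $(-)^\vee$ for the dual of a perfect complex.

\subsection*{Homology of prestacks}

The letter $R$ denotes a finitely presented connective cdga. A \emph{prestack} is a functor from such cdgas to spaces, extended to all connective cdgas by filtered colimits. For a perfect complex $\F$ on a prestack $Z$, put
\[
C^*(Z;\F)=\lim_{\Spec R\to Z}\F_R^\vee,\qquad C_*(Z;\F)=\colim_{\Spec R\to Z}(\F_R^\vee)^*.
\]
Thus $C^*(Z;\F)=\Hom(\F,\cO)$. Both are exact in $\F$. They take colimits in $Z$ to limits and colimits respectively. A map $(Z,\F)\to(Z',\F')$ consists of $f:Z\to Z'$ and $\F\to f^*\F'$. We call it a \emph{homological equivalence} if it induces equivalences on both $C^*$ and $C_*$.

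For $P$ perfect on $Z$, let $\bA(P)\to Z$ classify a free module $L$ of rank one together with a map $s:L\to P$. Let $\cL$ be the universal $L$. For cohomology the next lemma is due to Monier \cite{Mo}, whose proof we follow.

\begin{lem}\label{linear}
For every $a\in\Z$, the map $s^a:(\bA(P),\cL^a\otimes\F)\to(Z,\Sym^aP\otimes\F)$ is a homological equivalence, where $\Sym^aP=0$ for $a<0$.
\end{lem}
\begin{proof}
We may assume $Z=\Spec R$. We induct on $n\ge0$ such that $P$ has Tor-amplitude in $[-n,\infty)$. If $n=0$, then $\bA(P)$ is the realization of the action groupoid of $\Gm$ on $\Spec\Sym P^\vee$. Sections over this groupoid form the cobar complex of a representation of $\Gm$. That cosimplicial object is split, with limit $(\Sym^aP\otimes\F)^\vee$.

If $n>0$, stupid truncation gives $Q\to P$ with $Q$ of amplitude in $[0,\infty)$ and fibre $N$ of amplitude in $[1-n,0]$. Since $N$ is connective, $\bA(Q)\to\bA(P)$ is onto on components of points. So $\bA(P)$ is the realization of the \v Cech nerve $\bA(Q_\bullet)$, where $Q_m=Q\oplus N^{\oplus m}$. The lemma holds for each $Q_m$ by induction, and $|\Sym^aQ_\bullet|=\Sym^aP$. This last simplicial object is $a$-skeletal, so every exact functor preserves its realization.
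\end{proof}

If $Z$ has perfect cotangent complex $\bL=\bT^\vee$, we define its \emph{Hodge homology}
\[
H_*^{\Hdg}(Z)=\bigoplus_{k\ge0}H_*\big(Z;(\wedge^k\bL[-k])^\vee\big)=\bigoplus_{k\ge0}H_{*-2k}\big(Z;\Sym^k(\bT[-1])\big),
\]
and call $k$ the \emph{weight}. There are pushforwards, external products, and cap products with $H^*_{\Hdg}(Z)$, and they satisfy the projection formula. For a smooth projective variety, Zariski descent identifies Hodge homology with the dual of Hodge cohomology.

Let $\DR(R)$ be the Hodge-completed derived de Rham complex, with its filtration $F^k$ and graded pieces $\wedge^k\bL_R[-k]$. It computes the complex cohomology of $(\Spec\pi_0R)^{\rm an}$ \cite{Bh,CPTVV}. Hence $\DR(Z)=\lim\DR(R)$ computes the cohomology of the Betti realization $Z^{\Betti}$. We write $H_*(Z,\C)$ for $H_*(Z^{\Betti},\C)$.

\begin{lem}\label{ss}
The graded pieces of $\DR(Z)$ compute $H^*_{\Hdg}(Z)$. There is a convergent spectral sequence $E^1=H_*^{\Hdg}(Z)\Rightarrow H_*(Z,\C)$ in which $d^r$ lowers weight by $r$. It is natural, compatible with external products, and a module over the spectral sequence of $\DR(Z)$.
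\end{lem}
\begin{proof}
The total space of $\bT_Z^{\oplus k}$ is the functor $R\mapsto Z(R\oplus R^{\oplus k})$. So $\bA(\bT_Z^{\oplus k})$ is the colimit of the $\bA(\bT_R^{\oplus k})$ over $\Spec R\to Z$. Now $\wedge^k\bT$ is a natural summand of $\Sym^k(\bT^{\oplus k})$, so Lemma \ref{linear} gives
\[
C^*(Z;\wedge^k\bT)=\lim\wedge^k\bL_R,\qquad C_*(Z;\wedge^k\bT)=\colim(\wedge^k\bL_R)^*.
\]
(For Artin stacks the first formula is \cite[Prop.~1.14]{PTVV}.) We take the spectral sequence of the increasing filtration $F_k=\colim_R(\DR(R)/F^{k+1})^*$.

It remains to see that $\colim_k(\DR(R)/F^k)^*=\DR(R)^*$. The tower $H^i(\DR(R)/F^k)$ consists of vector spaces of countable dimension, and its $\lim$ and $\lim^1$ are finite-dimensional. If it were not Mittag-Leffler, its $\lim^1$ would have uncountable dimension. So it is pro-isomorphic to its limit $H^i(\DR(R))$.
\end{proof}

\subsection*{Chern characters}

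Let $\A$ be saturated, so $\A={\rm Perf}(A)$ for a smooth and proper dg-algebra $A$. We identify its Hochschild complex with the finite-dimensional graded space $\h=HH_*(\A)$. Let $\M(R)$ be the space of objects of $\A\otimes R$, and let $\bE$ be the universal object. By \cite{TVa}, $\M$ is a union of open derived Artin stacks locally of finite presentation, and $\bT_\M[-1]$ is $\cEnd=\cHom(\bE,\bE)$. There is a cyclically invariant trace $\tr:\cEnd\to\h\otimes\cO$. Let $\Phi:\M\times\M\to\M$ be direct sum, and let $\Psi:[*/\Gm]\times\M\to\M$ be tensoring by $\cL$.

There is a natural equivalence of algebras $HH(R)\simeq\bigoplus_j\wedge^j\bL_R[j]$, under which the degree $m$ map $\psi^m$ of the circle acts by $m^j$ in weight $j$ \cite{TVe,BN}. The classes of identity maps in $HH(\A\otimes R)=\h\otimes HH(R)$ therefore define
\[
\ch=\sum_{j\ge0}\ch_j,\qquad\ch_j\in\h\otimes H^*_{\Hdg}(\M)\text{ of weight }j.
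\]
For $\ga\in HH_n(\A)^*$, the class $\ch_j(\ga)$ has degree $2j+n$. For $\A={\rm Perf}(\C)$ we get the usual Chern character of a perfect complex.

A dg-functor $B:\A^{\rm op}\otimes\A\to{\rm Perf}(\C)$ gives a perfect complex $\B$ on $\M\times\M$. It also induces a pairing $\chi$ on $\h$ with $\tr B(f,f')=\chi(\tr f,\tr f')$. For $B=\Hom$ this is the \emph{Euler pairing}, which is non-degenerate \cite{Sh}.

\begin{lem}\label{chern}
\begin{itemize}
\item[1.] As a polynomial function on $\cEnd$, the class $j!\,\ch_j$ is $f\mapsto\tr(f^j)$.
\item[2.] $\Phi^*\ch=\ch\boxtimes1+1\boxtimes\ch$ and $\Psi^*\ch=e^\tau\boxtimes\ch$, where $\tau=c_1(\cL)$.
\item[3.] $\ch_n(\B)=\sum_{j+k=n}(-1)^j\chi(\ch_j\boxtimes\ch_k)$.
\end{itemize}
\end{lem}
\begin{proof}
Every step below is natural in $E\in\M(R)$. Put $U=\Spec R$. On the loop space $\Spec HH(R)=U\times_{U\times U}U$, the pullback of $E$ has a monodromy automorphism $g$. We claim that $\ch(E)=\tr g$. Let $\mathcal H=\cHom({\rm pr}_1^*E,{\rm pr}_2^*E)$ on $U\times U$. Taking Hochschild homology first over $A$ and then over $R$ exhibits the map $\cEnd\to HH(\A\otimes R)$ as $\Delta^*$ of
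\[
\mathcal H\longrightarrow\Delta_*\Delta^*\mathcal H\xrightarrow{\ \tr\ }\h\otimes\Delta_*\cO.
\]
After applying $\Delta^*$, the first arrow compares the two identifications of $\mathcal H$ with $\cEnd$ on the loop space. It thus sends the identity to $g$, as claimed.

Write $g=1+g_1+g_2+\cdots$ by weight. The identification $\bT_\M[-1]=\cEnd$ is obtained by differentiating monodromy at the constant loops. So $g_1$ is the pullback of the tautological section of $\cEnd\otimes\bL_\M[1]$. Since $\psi^m\tr g=\tr g^m$, we have
\[
\tr\big((g-1)^j\big)=\sum_m(-1)^{j-m}\binom jm\psi^m\ch(E).
\]
In weight $j$ this reads $\tr(g_1^j)=j!\,\ch_j$, which is part 1. Parts 2 and 3 follow by taking traces of the monodromies $g\oplus g'$, $g_\cL\cdot g$ and $B(g^{-1},g')$.
\end{proof}

\section{Graded vertex algebras}

We use the conventions of \cite{Kac}, and replace the group algebra in a lattice vertex algebra by a more general algebra. Fix the following data:
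\begin{itemize}
\item a finite-dimensional graded space $\h$ with a supersymmetric form $(\,,)$;
\item an abelian group $K$ with a bilinear form $\chi:K\times K\to\Z$, for which we put $(\al,\be)=\chi(\al,\be)+\chi(\be,\al)$;
\item a graded-commutative algebra $\La=\bigoplus_{\al\in K}\La_\al$, and a derivation $\pd_0:\La\to\h\otimes\La$ whose components commute and preserve each $\La_\al$.
\end{itemize}
We require that
\begin{equation}\label{rank}
(\pd_0\la,\pd_0\la')=(\al,\be)\la\la'\qquad(\la\in\La_\al,\ \la'\in\La_\be).
\end{equation}

Put $V=\La\otimes\SSym(\h\otimes t^{-1}\C[t^{-1}])$, with multiplication $m$. The element $h_{-j}=h\otimes t^{-j}$ has weight $j$ and degree $|h|+2j$. Extend $\pd_0$ to $V$ by $\pd_0h_{-i}=0$. For $j\ge1$, let $\pd_j:V\to\h\otimes V$ be the $\La$-linear derivation with
\[
\pd_jh_{-i}=\delta_{ij}\,h/(j-1)!.
\]
Let $h_{-j}$ act by multiplication, and put $h_j=j!\,(h,\pd_j)$ for $j\ge0$. Then $[h_i,h'_j]=i\delta_{i,-j}(h,h')$. Writing $(h\otimes v)_{-j}=h_{-j}v$, define a derivation $T$ by $Th_{-j}=jh_{-j-1}$ and $T\la=(\pd_0\la)_{-1}$. On generators one checks
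\begin{equation}\label{comm}
[\pd_0,T]=0,\qquad[\pd_j,T]=\pd_{j-1}\quad(j\ge1).
\end{equation}
Let $\langle\pd_j,\pd_k\rangle$ be the operator on $V\otimes V$ given by $\pd_j\otimes\pd_k$ followed by the form on $\h$, and put
\[
S(z)=\exp\Big(\sum_{j+k\ge1}(-1)^{j-1}(j+k-1)!\,z^{-j-k}\langle\pd_j,\pd_k\rangle\Big).
\]

\begin{prop}\label{lattice}
The space $V$ is a vertex algebra with vacuum $1$, translation operator $T$, and fields
\begin{equation}\label{Y}
Y(v,z)w=(-1)^{\chi(\al,\be)}z^{(\al,\be)}\,m(e^{zT}\otimes1)S(z)(v\otimes w)\qquad(v\in V_\al,\ w\in V_\be).
\end{equation}
\end{prop}
\begin{proof}
Formula (\ref{Y}) gives $Y(h_{-1},z)=h(z):=\sum_nh_nz^{-n-1}$. For $\la\in\La_\al$ it gives
\[
Y(\la,z)w=(-1)^{\chi(\al,\be)}z^{(\al,\be)}\exp\Big(\sum_{j\ge1}\frac{a_{-j}}jz^j\Big)\exp\Big(-\sum_{j\ge1}\frac{a_j}jz^{-j}\Big)\la w,
\]
where $a$ denotes $\pd_0$ applied to $\la$ only. These are the usual lattice fields, except that the vector $a$ has commuting operators as coordinates. The usual calculations \cite[\S5.4]{Kac} show that they are mutually local and $T$-covariant. The one change is that $\langle\pd_0,\pd_0\rangle$ appears in place of the inner product of two lattice vectors, and by (\ref{rank}) it may be replaced by the integer $(\al,\be)$.

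The reconstruction theorem \cite[Thm.~4.5]{Kac} now makes $V$ a vertex algebra. Its fields are determined by
\[
Y(h_{-j}v,z)=\frac1{(j-1)!}:\!\frac{d^{j-1}h(z)}{dz^{j-1}}\,Y(v,z)\!:.
\]
The right side of (\ref{Y}) obeys the same recursion, because $e^{zT}$ is multiplicative and
\[
[S(z),h_{-j}\otimes1]=\sum_{k\ge0}(-1)^{j-1}\binom{j+k-1}kz^{-j-k}(1\otimes h_k)S(z).\qedhere
\]
\end{proof}

\begin{dfn}\label{latdef}
We call $V$ the \emph{lattice vertex algebra on $\h$ with coefficients in $\La$}. It is a graded vertex algebra once degrees in $V_\al$ are raised by $(\al,\al)$.
\end{dfn}

If $\La=\C[K]$ and $\pd_0e^\al=\iota(\al)\otimes e^\al$ for an isometry $\iota:K\to\h$, we recover the super-lattice vertex algebras of \cite{Gr,BLM}.

\section{Homology calculations}

We start with the homology of tautological complexes. For $G\in\A$, put $W_G=\cHom(G,\bE)$ and $W^G=\cHom(\bE,G)$. These are perfect on $\M$. The following is an analogue of the Yoneda lemma for strict polynomial functors \cite{FS}. The idea is that a stack of exact triangles is linear over $\M$ in two ways, with opposite weights.

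\begin{prop}\label{fft}
For $G,G_1,\dots,G_k\in\A$, composition of morphisms gives a homological equivalence on $\M$
\[
\Sym^kW_G\otimes\bigotimes_{j=1}^kW^{G_j}\longrightarrow\bigotimes_{j=1}^k\Hom(G,G_j)\otimes\cO.
\]
\end{prop}
\begin{proof}
Let $\X$ classify a free module $L$ of rank one together with an exact triangle
\[
G\otimes L\longrightarrow E\longrightarrow E''.
\]
Let $p,q:\X\to\M$ be given by $E$ and $E''$. The triangle is determined by its first map. So over $p$ we have $\X=\bA(W_G)$, with universal line $\cL$. It is also determined by $E''\to G\otimes L[1]$. So over $q$ we have $\X=\bA(W^G[1])$, with universal line $\cL^{-1}$. By Lemma \ref{linear} for $q$,
\begin{equation}\label{vanish}
C^*(\X;\cL^b\otimes q^*\F)=0=C_*(\X;\cL^b\otimes q^*\F)\qquad(b>0)
\end{equation}
for every perfect $\F$.

On $\X$ there are exact triangles
\[
\cL\otimes q^*W^{G_j}\longrightarrow\cL\otimes p^*W^{G_j}\longrightarrow\Hom(G,G_j)\otimes\cO.
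\]
The tensor product of the second arrows is a map
\[
\cL^k\otimes\bigotimes_jp^*W^{G_j}\longrightarrow\bigotimes_j\Hom(G,G_j)\otimes\cO_\X.
\]
Its fibre has a finite filtration with pieces $\cL^b\otimes q^*\F$ where $b>0$. By (\ref{vanish}) it is a homological equivalence. Lemma \ref{linear} for $p$, with $a=k$ on the left and $a=0$ on the right, identifies its effect on $C^*$ and $C_*$ with that of the map in the statement.
\end{proof}

Let $\bD=\bigoplus_k\bD_k$ be the free graded-commutative algebra on symbols $\ch_j(\ga)$ with $j\ge1$, linear in $\ga\in\h^*$. Each weight space $\bD_k$ is finite-dimensional. From now on $V=\bigoplus_kV_k$ is $H_*^{\Hdg}(\M)$, graded by weight. It is a graded-commutative algebra under $\Phi_*$, and $\La$ is its part of weight zero.

\begin{thm}\label{free}
The map $H^*(\M,\cO)\otimes\bD\to H^*_{\Hdg}(\M)$ is an isomorphism. There is an isomorphism of $\La$-algebras
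\[
V\cong\La\otimes\SSym(\h\otimes t^{-1}\C[t^{-1}])
\]
under which $\cap\,\ch_j$ is $\pd_j$ for all $j\ge0$, where $\pd_0|_\La$ is defined to be $\cap\,\ch_0$.
\end{thm}
\begin{proof}
Let $G$ be a generator with endomorphism algebra $A$. Put $W=W_G$ and $W'=W^G$, so that $\cEnd=W\otimes_AW'$. Apply Proposition \ref{fft} to $G^{\oplus k}$ and $G_1=\dots=G_k=G$, and take the summand which is linear in each copy of $G$. This gives a homological equivalence
\[
W^{\otimes k}\otimes W'^{\otimes k}\longrightarrow\bigoplus_{\sigma\in S_k}A^{\otimes k}\otimes\cO,\qquad
\bigotimes_iw_i\otimes\bigotimes_jw'_j\longmapsto\Big(\bigotimes_jw'_jw_{\sigma(j)}\Big)_\sigma.
\]
It is a map of $A^{\otimes k}$-bimodules, if the right action on the summand $\sigma$ is twisted by $\sigma$. Tensor it with the diagonal bimodule over the enveloping algebra of $A^{\otimes k}$. As $A$ is smooth, the new cone lies in the thick subcategory generated by the old one. So we obtain a homological equivalence
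\begin{equation}\label{traces}
\cEnd^{\otimes k}\longrightarrow\bigoplus_{\sigma\in S_k}\h^{\otimes{\rm cycles}(\sigma)}\otimes\cO.
\end{equation}
Put $f_j=w_jw'_j$. The factor of (\ref{traces}) belonging to a cycle $(j,\sigma j,\dots)$ is the Hochschild class of $w'_jw_{\sigma j}\cdot w'_{\sigma j}w_{\sigma^2j}\cdots$, which is $\tr(f_jf_{\sigma j}\cdots)$.

Let $P_k=\bigoplus_\sigma(\h^*)^{\otimes{\rm cycles}(\sigma)}$ be the space of these products of traces. By (\ref{traces}),
\[
H^*(\M;\cEnd^{\otimes k})=H^*(\M,\cO)\otimes P_k,\qquad H_*(\M;\cEnd^{\otimes k})=\Hom(P_k,\La).
\]
Since the trace is cyclic, $S_k$ preserves $P_k$ and acts by conjugating $\sigma$ and relabelling cycles. The invariants have a basis of monomials of weight $k$ in the functions $\ga(\tr f^j)$. By Lemma \ref{chern}(1) they form $\bD_k$. Taking invariants proves the first assertion, and shows that cap product is an isomorphism
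\begin{equation}\label{cap}
V_k\xrightarrow{\ \sim\ }\Hom(\bD_k,\La).
\end{equation}

Use (\ref{cap}) to define $h_{-j}\in V_j$ by requiring that $h_{-j}\cap\ch_j=h/(j-1)!$ and that $h_{-j}$ kill decomposable elements of $\bD_j$. For $0\le i<j$, the class $h_{-j}\cap\ch_i$ is killed by $\bD_{j-i}$, so it is zero. When $i=0$ this uses $1\cap\ch_0=0$. By Lemma \ref{chern}(2), every $\cap\,\ch_j$ is a derivation. So the map of $\La$-algebras $\La\otimes\SSym(\h\otimes t^{-1}\C[t^{-1}])\to V$ takes $\pd_j$ to $\cap\,\ch_j$. Its composite with (\ref{cap}) is the perfect pairing of polynomials with constant coefficient differential operators. Hence it is an isomorphism.
\end{proof}

For the rest of this section $\A={\rm Perf}(X)$ with $X$ smooth and projective, so $HH_n=\bigoplus_{a-b=n}H^{a,b}(X)$. By Blanc \cite[Thm.~4.21]{Bl} and Antieau--Heller \cite[Thm.~2.3]{AH}, direct sum makes $\M^{\Betti}$ the infinite loop space of $K^{\sst}(X)$. In other words, it is the group completion of the space of algebraic maps from $X$ to Grassmannians (see \cite[\S\S2, 4]{Gr}). The Milnor--Moore theorem, which needs no finiteness in homology, gives
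\begin{equation}\label{MM}
H_*(\M,\Q)=\Q[K_0^{\sst}(X)]\otimes\SSym\big(K_{>0}^{\sst}(X)\otimes\Q\big).
\end{equation}

Let $\K(R)$ be the connective spectrum of the monoid $\M(R)$. The Chern character to negative cyclic homology gives natural maps of spectra $\K(R)\to F^p\DR(X\times\Spec R)[2p]$ \cite{We,TVe}. Splitting them by the Hodge decomposition of $X$, we obtain
\[
\mu_j:\K\longrightarrow\h\otimes F^j\DR[2j]\qquad(j\ge1).
\]
The leading term of $\mu_j$ is $\ch_j$. In Betti cohomology, the component of $\mu_j$ along $H^{a,b}(X)$ is that of $\ch_{a+j}(\bE)$. So evaluation of all the $\mu_j$ on $K_i^{\sst}(X)$ is the map $c_i$.

By a \emph{projective family} we mean a map $S\to\M$ from a smooth connected projective variety.

\begin{lem}\label{proj}
A linear combination of descendents in $H^i(\M,\C)$ which vanishes on every projective family is zero.
\end{lem}
\begin{proof}
We may assume $i>0$. Spaces of maps from $X$ to Grassmannians are open in Quot schemes $Q$, which are projective and map to $\M$. By the group completion theorem, translates of the images of the $H_*(Q)$ span $H_*(\M)$. Our class is translation invariant, so it suffices to show that it vanishes on each $Q$. The descendents span a pure Hodge substructure of weight $i$ in $H^i(Q)$. The kernel of pullback to a resolution of $Q_{\rm red}$ has weights less than $i$ \cite[Prop.~8.2.5]{De}, so it meets this substructure trivially.
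\end{proof}

Let $\sH$ be the colimit of $H_*(S,\Q)$ over the ordinary category of isomorphism classes of projective families. Each $\sH_i$ is a direct sum of polarizable Hodge structures of weight $-i$. There is a map $\sH\to H_*(\M,\Q)$. The Hodge decomposition also gives a map $\sH_\C\to V$. Since the spectral sequence of $S$ degenerates, a class of type $(-r,-s)$ goes to a permanent cycle of weight $r$ in $V$, and to an element of $F_rH_*(\M,\C)$.

\begin{lem}\label{hopf}
There is a Hopf algebra structure on $\sH$, compatible with Hodge structures and with the maps above. If $\Pi$ is its space of primitives, then $\sH=\Q[K_0^{\sst}(X)]\otimes\SSym(\Pi)$.
\end{lem}
\begin{proof}
The same colimit can be formed for any presheaf of sets on smooth connected projective varieties. It preserves colimits and satisfies the K\"unneth formula on representable presheaves, hence on all presheaves. So direct sum and the diagonal make $\sH$ a bicommutative bialgebra. Two points in one component of $\M$ are joined by a chain of smooth curves $C$, and a perfect complex on $X\times C$ extends to $X\times\overline C$. Thus $\sH_0=\Q[K_0^{\sst}(X)]$, and the Milnor--Moore theorem applies.
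\end{proof}

\begin{thm}\label{coh}
There is an isomorphism of graded algebras (\ref{Lambda}). The image $F_0$ of $\La$ in $H_*(\M,\C)$ is $\C[K_0^{\sst}(X)]\otimes\SSym(\bigoplus_{i>0}\ker c_i)$.
\end{thm}
\begin{proof}
We compute the spectral sequence of Lemma \ref{ss}, which is one of algebras. Since $\ch_j$ lifts to $\mu_j$, the derivations $\pd_j$ for $j\ge1$ act on every page and commute with the differentials.

\emph{Step 1: permanent cycles.} Let $v\in\Pi_\C$ have type $(-j,-s)$ with $j\ge1$. Since $v$ is primitive, (\ref{cap}) shows that its image in $V$ is $h_{-j}$, where $h=(j-1)!\langle v,\ch_j\rangle$. Let $\fu_j\subset\h$ be the span of these $h$. Then $h_{-j}$ is a permanent cycle for $h\in\fu_j$.

By Lemma \ref{hopf}, $\ga\in\fu_j^\perp$ if and only if $\ch_j(\ga)$ vanishes on all projective families. On such a family, $\mu_j(\ga)$ is the class $\ch_j(\ga)$ and has pure holomorphic degree $j$. So by Lemma \ref{proj}, a sum $\sum_j\mu_j(\ga_j)$ is zero in $H^*(\M,\C)$ if and only if $\ga_j\in\fu_j^\perp$ for all $j$. Therefore
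\begin{equation}\label{coker}
\bigoplus_i\coker c_i=\bigoplus_{j\ge1}(\h/\fu_j)[2j].
\end{equation}
For $j\ge\dim X$ we have $\fu_j=\h$, because $\ch_j(\ga)$ is nonzero on the family $\cO_\Delta\boxtimes\cO(1)$ over $X\times\mathbb P^j$ whenever $\ga\ne0$.

\emph{Step 2: Chern--Simons classes.} Let $\ga\in\fu_j^\perp$ be homogeneous, and let $i$ be the degree of $\mu_j(\ga)$. Betti realization preserves colimits and finite products. Hence homotopy classes of natural maps of spectra $\K\to\DR[i]$ are homomorphisms $K_i^{\sst}(X)\to\C$. By Step 1, $\mu_j(\ga):\K\to F^j\DR[i]$ becomes null in $\DR[i]$. It therefore lifts to $(\DR/F^j)[i-1]$. Projecting to $\DR/F^1=\cO$ gives a class $f_\ga\in H^{i-1}(\M,\cO)$ which survives to the page $E_j$ in cohomology, with
\[
d_jf_\ga=\ch_j(\ga),\qquad\Phi^*f_\ga=f_\ga\boxtimes1+1\boxtimes f_\ga.
\]
In particular $\cap f_\ga$ is a derivation of $V$. By (\ref{cap}) it kills every $h_{-l}$.

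We can arrange that this derivation is locally nilpotent on $\La$. Inverting $f_\ga$ commutes with the colimit defining $\La$, so it is enough to check this on each $(\pi_*R)^*$. If $i>1$, then $f_\ga$ vanishes in $\pi_*R$. If $i<1$, it maps $(\pi_nR)^*$ to $(\pi_{n+i-1}R)^*$, and $R$ is connective. If $i=1$, then $f_\ga$ is constant on projective curves, hence on the $\C$-points of each $\M_\al$. Subtracting this additive locally constant function preserves the properties above, and makes $f_\ga$ nilpotent in every $\pi_0R$.

\emph{Step 3: the differentials.} We show by induction that
\[
E^j=\La^{(j)}\otimes\SSym\Big(\bigoplus_{l<j}\fu_l\,t^{-l}\oplus\bigoplus_{l\ge j}\h\,t^{-l}\Big)
\]
for a quotient $\La^{(j)}$ of $\La$. The case $j=1$ is Theorem \ref{free}. The derivation $d^j$ kills $\La^{(j)}$ and every $\fu_l\,t^{-l}$. For $l>j$, the element $d^jh_{-l}$ has positive weight and is killed by all $\pd_n$ with $n\ge1$, so it is zero. Thus $E^j$ is a Koszul complex on the elements $\la_h=d^jh_{-j}\in\La^{(j)}$, for $h\in\h/\fu_j$.

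Applying $d^j$ to $h_{-j}\cap f_\ga=0$ gives
\[
\la_h\cap f_\ga=\pm h_{-j}\cap\ch_j(\ga)=\pm\ga(h)/(j-1)!\qquad(\ga\in\fu_j^\perp).
\]
So $\La^{(j)}$ carries commuting locally nilpotent derivations dual to the $\la_h$. By Taylor's formula it is freely generated by the $\la_h$ over their common kernel. With $\La^{(j+1)}=\La^{(j)}/(\la_h)$, we get
\begin{equation}\label{step}
\La^{(j)}\cong\La^{(j+1)}\otimes\SSym\big((\h/\fu_j)[2j-1]\big).
\end{equation}
The Koszul complex therefore has the claimed homology $E^{j+1}$.

\emph{Step 4: the limit.} By Step 1, the pages are eventually constant. By Step 3, no nonzero element of positive weight in $E^\infty$ is killed by all $\pd_j$ with $j\ge1$. Hence $\La^{(\infty)}=F_0$ is the common kernel of the operators $\cap\,\mu_j$ on $H_*(\M,\C)$. In terms of (\ref{MM}), these are the constant coefficient derivations given by the components of the $c_i$. Their common kernel is $\C[K_0^{\sst}(X)]\otimes\SSym(\bigoplus_{i>0}\ker c_i)$. Now (\ref{coker}) and (\ref{step}) give (\ref{Lambda}).
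\end{proof}

The $k$th Chern class of a perfect complex lifts to $F^k\DR$, so the next theorem contains Theorem \ref{second}(1).

\begin{thm}\label{alg}
If $x\in H^{2k}(\M_\al,\Q)$ lifts to $H^{2k}(F^k\DR(\M_\al))$, then $x$ is a polynomial in descendents.
\end{thm}
\begin{proof}
Let $N\subset K_{>0}^{\sst}(X)\otimes\Q$ be the common kernel of all descendents, and let $\overline K$ be the quotient. In degree $i$, $\overline K$ embeds in $\bigoplus_pH^{2p-i}(X,\Q(p))$. By Lemma \ref{proj}, $\overline K$ is the image of the morphism of Hodge structures from $\Pi$ to this sum. Choose a Hodge substructure $I\subset\Pi$ which maps isomorphically to $\overline K$. By (\ref{MM}),
\[
H_*(\M_\al,\Q)=e^\al\SSym(N)\otimes\SSym(I).
\]

Let $n\in e^\al\SSym(N)$ have positive degree. Let $y\in\SSym(I)_\C$ have type $(-r,-s)$, with $\deg n+r+s=2k$. Theorem \ref{coh} gives $n\in F_0$, so $ny\in F_r$ and $n\bar y\in F_s$. One of $r,s$ is less than $k$, and $x$ annihilates $F_{k-1}$. So one of $x(ny)$ and $x(n\bar y)$ is zero. They are complex conjugate, so both are zero.

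Thus $x$ is a functional on $\SSym(\overline K)$. The space $\overline K$ is finite-dimensional in each degree and its dual is spanned by descendents, so $x$ is a polynomial in them.
\end{proof}

\section{Field calculations}

We return to an arbitrary saturated $\A$. Fix a dg-functor $B$ as in section 2; the main case is $B=\Hom$. Let $K=\pi_0(\M^{\Betti})$, and let $\chi(\al,\be)$ be the rank of $\B$ on $\M_\al\times\M_\be$. On both $K$ and $\h$, write $(\,,)$ for the symmetrization of $\chi$. Put $\Theta=\B^\vee\oplus\sigma^*\B$, where $\sigma$ exchanges the factors.

By Lemma \ref{linear}, $H_*^{\Hdg}([*/\Gm])$ has a basis $t_0,t_1,\dots$ dual to the powers of $\tau$. Put $\mathcal D(z)v=\sum_iz^i\Psi_*(t_i\boxtimes v)$. For $v,w$ supported on $\M_\al,\M_\be$, Joyce's formula \cite{Jo,GJT} is
\begin{equation}\label{joyce}
Y(v,z)w=(-1)^{\chi(\al,\be)}z^{(\al,\be)}\,\Phi_*(\mathcal D(z)\boxtimes1)\Big((v\boxtimes w)\cap\sum_{i\ge0}z^{-i}c_i(\Theta)\Big).
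\end{equation}
Hodge homology is not $\bA^1$-invariant, so it is not among the theories for which Joyce proves the vertex algebra axioms. We will obtain them from Proposition \ref{lattice}.

\begin{lem}\label{transl}
Under the isomorphism of Theorem \ref{free}, $\mathcal D(z)=e^{zT}$.
\end{lem}
\begin{proof}
By Lemma \ref{chern}(2) and the projection formula,
\[
\pd_j\mathcal D(z)=\mathcal D(z)\sum_{i=0}^j\frac{z^i}{i!}\pd_{j-i}.
\]
By (\ref{comm}), $e^{zT}$ satisfies the same relation. In both series the constant term is the identity and the coefficient of $z^i$ raises weight by $i$. An element of positive weight is determined by its images under the $\pd_j$ with $j\ge1$. So the two series agree, by induction on the weight of the output.
\end{proof}

\begin{thm}\label{fields}
Formula (\ref{joyce}) makes $H_*^{\Hdg}(\M)$ a graded vertex algebra. Theorem \ref{free} identifies it with the lattice vertex algebra on $HH_*(\A)$ with coefficients in $\La$.
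\end{thm}
\begin{proof}
By Lemma \ref{chern}(3), cap product with $\ch_n(\Theta)$ acts on external products as
\[
\sum_{j+k=n}(-1)^k\langle\pd_j,\pd_k\rangle.
\]
For $n=0$ this proves (\ref{rank}), since $\Theta$ has rank $(\al,\be)$. By Newton's identity
\[
\sum_{i\ge0}z^{-i}c_i(\Theta)=\exp\Big(\sum_{n\ge1}(-1)^{n-1}(n-1)!\,z^{-n}\ch_n(\Theta)\Big),
\]
cap product with the total Chern class is $S(z)$. By Lemma \ref{transl}, (\ref{joyce}) is therefore the formula (\ref{Y}), and Proposition \ref{lattice} applies.
\end{proof}

Following \cite{BLM}, the \emph{vertex algebra for pairs} is the one attached to the category $\A\times\A$ and the functor $B((E,F),(E',F'))=\Hom(F\oplus E[1],F')$.

\begin{cor}\label{conf}
If $(\,,)$ is non-degenerate on $\h$, then $H_*^{\Hdg}(\M)$ has a conformal element of central charge $\sum_n(-1)^n\dim HH_n(\A)$. The operator $L_0$ acts on classes of weight $k$ on $\M_\al$ by $k+\frac12(\al,\al)$. The hypothesis holds for the vertex algebra for pairs of every saturated dg-category.
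\end{cor}
\begin{proof}
Take the usual Virasoro element of the free superbosons $h(z)$, whose central charge is the superdimension of $\h$ \cite[\S3.5]{Kac}. For $n\ge-1$ its modes are
\[
L_n=\sum_{j\ge1}(j+n)!\,(\pd_{j+n})_{-j}+\frac12\sum_{j+k=n}j!\,k!\,(\pd_j,\pd_k).
\]
Thus $L_{-1}=T$, and $L_0$ is the weight plus $\frac12(\pd_0,\pd_0)$. Restricting $\ch_0(\Theta)$ to the diagonal shows that $(\pd_0,\pd_0)=(\al,\al)$ on $\M_\al$.

For pairs, the form on $HH_*(\A)^{\oplus2}$ has block matrix $\left(\begin{smallmatrix}0&-\chi\\-\chi^t&\chi+\chi^t\end{smallmatrix}\right)$, where $\chi$ is the Euler pairing. It is non-degenerate because $\chi$ is.
\end{proof}

For $\A={\rm Perf}(X)$ this proves Theorem \ref{second}(2). On descendents, the transpose of $L_n$ is the derivation $\ch_j\mapsto j(j+1)\cdots(j+n)\,\ch_{j+n}$ plus multiplication by $\sum_{j+k=n}j!\,k!\,\chi(\ch_j,\ch_k)$. The index $j$ here is the form degree. This accounts for the shift by Hodge degree in the descendents of \cite{BLM}.

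\end{document}
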